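\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Free boundary minimal disks of unbounded area in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Fraser and Li, the embedded free boundary minimal surfaces of a fixed topological type in a convex body with positively curved boundary form a compact set. We show that compactness fails in $\R^3$ when the boundary is only convex and strictly mean convex. The body $\{x^2+y^2+z^4\le1\}$ contains embedded free boundary minimal disks of arbitrarily large area and Morse index. So does every convex, strictly mean convex body of revolution whose Gauss curvature vanishes on the equator. When that curvature is a small number $\kappa>0$, we find disks with area of the order $(\kappa|\log\kappa|)^{-1/2}$.
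\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth compact domain. A \emph{free boundary minimal surface} in $\Omega$ is a critical point $\Sigma$ of the area among surfaces whose boundary may slide on $\partial\Omega$. The Euler--Lagrange equations are
\[
H_\Sigma=0\quad\text{on }\Sigma,\qquad \Sigma\perp\partial\Omega\quad\text{along }\partial\Sigma=\Sigma\cap\partial\Omega .
\]
Every convex body contains an embedded disk of this kind, by the work of Struwe \cite{Struwe} and Gr\"uter and Jost \cite{GJ}; see \cite{HK,SSWZ} for recent existence results. In a ball all such disks are flat, as Nitsche proved \cite{Nitsche}. Non-planar ones were found in elongated ellipsoids by Petrides \cite{Petrides}, Haslhofer and Ketover \cite{HK} and Schulz \cite{Schulz}.

The basic a priori estimate of the theory is due to Fraser and Li \cite[Theorem 1.2 and Proposition 3.4]{FL}. If both principal curvatures of $\partial\Omega$ are at least $k>0$, an embedded free boundary minimal surface with genus $g$ and $b$ boundary components satisfies
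\begin{equation}\label{FL}
|\partial\Sigma|\le \frac{4\pi(g+b)}{k},
\end{equation}
and the set of these surfaces is smoothly compact. This holds more generally in three-manifolds of nonnegative Ricci curvature, and it is the free boundary counterpart of the theorem of Choi and Schoen \cite{CS}.

The question of how much curvature such a theorem needs goes back to White \cite{Brothers}. For closed surfaces, sequences with fixed topology and unbounded area or index were constructed in \cite{CM,HNR}, and by Colding and De Lellis \cite{CDL} in positive scalar curvature. Carlotto and Franz \cite{CF} gave free boundary examples in manifolds with positive scalar curvature and mean convex boundary. In all of these works the ambient metric is designed for the purpose. They leave open the case of Euclidean domains, where only the boundary can be chosen: does compactness persist if $\partial\Omega$ is merely convex, or merely strictly mean convex? As far as we know, this was undecided even for disks.

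In this paper we show that the answer is negative, even if both conditions hold and the boundary is algebraic.

\begin{theorem}[Main Theorem]\label{thm1}
Let $\Omega\subset\R^3$ be a smooth, convex and strictly mean convex body of revolution about the $z$-axis, with maximal radius $1$. Assume that the Gauss curvature of $\partial\Omega$ vanishes on a circle of maximal radius. Then there are $c,C>0$ such that, for every integer $N\ge C$, the body $\Omega$ contains an embedded free boundary minimal disk $\Sigma_N$ with the following properties.
\begin{enumerate}
\item Its area satisfies
\[
cN\le|\Sigma_N|\le\pi N+C .
\]
\item It is symmetric about the plane $\{y=0\}$, its horizontal sections are connected, and $\int_{\Sigma_N}|\nabla z|^2\le C$.
\item Outside any neighborhood of the union of the horizontal sections of $\Omega$ of radius $1$, its area is bounded independently of $N$.
\item Its Morse index tends to infinity with $N$.
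\end{enumerate}
\end{theorem}

The theorem applies to
\[
\Omega=\{x^2+y^2+z^4\le1\},
\]
whose boundary contains no segment and has positive Gauss curvature away from a single circle. It also applies to bodies that are arbitrarily close to the unit ball in $C^{1,\alpha}$, $\alpha<1$, obtained by flattening the sphere slightly along the equator.

Theorem \ref{thm1} is the limiting case of a quantitative statement. Up to a similarity, a smooth, convex and strictly mean convex body of revolution has the form
\[
\Omega=\{x^2+y^2\le f(z)\},
\]
where $f\in C^\infty(\R)$, the set $I=\{f\ge0\}$ is a compact interval on which $\sqrt f$ is concave, $\max f=f(0)=1$, and for some $B\ge1$
\begin{equation}\label{B}
I\subset[-B,B],\qquad \max_{j\le6}|f^{(j)}|\le B\quad\text{and}\quad f+\tfrac14(f')^2\ge B^{-2}\quad\text{on }I .
\end{equation}
The last condition says that the poles are not flat. The Gauss curvature on the equator $\{z=0\}$ is
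\[
\kappa=-\tfrac12f''(0)\ge0 .
\]

\begin{theorem}\label{thm2}
There are $c,C>0$, depending only on $B$, such that $\Omega$ contains an embedded free boundary minimal disk $\Sigma_N$ with properties {\rm(1)} and {\rm(2)} whenever
\begin{equation}\label{range}
N\ge C,\qquad \kappa N^2\log N\le c .
\end{equation}
\end{theorem}

For example, let $A(\kappa)$ be the largest area of an embedded free boundary minimal disk in the positively curved body $\{x^2+y^2+\kappa z^2+z^4\le1\}$. Theorem \ref{thm2} and \eqref{FL} give
\[
\frac{c}{\sqrt{\kappa|\log\kappa|}}\le A(\kappa)\le\frac C\kappa\qquad\text{for small }\kappa>0 .
\]
Thus a negative power of $k$ is unavoidable in \eqref{FL}, even in a smoothly precompact family of bodies. We do not determine the optimal power.

\medskip
The following heuristic picture, which is not used in the proofs, explains the range \eqref{range}. Take $N$ nearly horizontal disks in a slab of height $\ell$ around the equator. Join consecutive ones by small half-catenoids, placed alternately at the two ends of a diameter. A neck of size $\tau$ keeps its two sheets at a distance of order $\tau|\log\tau|$ and pulls them together with a force of order $\tau$. The wall drives each sheet away from the equator with a force of order $\kappa\ell+\ell^3$. Equilibrium therefore requires
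\[
N^2(\kappa+\ell^2)\,|\log\ell|\sim1 ,
\]
which can be solved for $\ell$ when $\kappa N^2\log N$ is small.

We do not glue these pieces together. We stretch $\Omega$ along its axis by a factor $a$, and follow the branch of minimal disks that bifurcates from the meridian section $\{x=0\}$ at the $N$-th degeneracy value $a_N>1$. The balance of forces enters as an a priori estimate, which obliges the branch to come back to $a=1$.

There are two obstacles. First, a rotationally invariant minimal disk is flat, so the problem cannot be reduced to an ordinary differential equation. Nevertheless a form of Sturm's theory survives. The coordinates $x$ and $y$ solve the same Steklov problem, and the positivity of $y$ on one half of the disk forces $x$ to be a simple even eigenfunction. Its position $N$ in the spectrum is then constant along the branch, and it bounds the area.

Second, \eqref{FL} is not available, and the branch could degenerate by closing its necks. We compare the largest vertical flux through the disk with its height $\ell$ in two ways, once through the necks and once through the wall. Under \eqref{range} the two inequalities are incompatible at $\ell=N^{-3}$. Above this height no neck can close.

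\medskip
The idea of bifurcating globally from a planar solution in a stretched body was used by Bettiol and Piccione \cite{BP} for rotational minimal spheres in three-dimensional ellipsoids. There the equation is an ordinary one, compactness comes from \cite{CS}, and the branches go to $a=\infty$; ours go the opposite way. The use of Steklov eigenvalues for free boundary minimal surfaces comes from Fraser and Schoen \cite{FS}, and our area bound is the inequality of Hersch, Payne and Schiffer \cite{HPS}. We work with the boundary values of a conformal parametrization, as in the theory of half-harmonic maps \cite{DR,MS}. Balancing formulas for fluxes and necks are classical; see \cite{KKS,Traizet}.

\subsection{Scheme of the proof}
In Section \ref{s2} we write the problem on the unit disk and single out a class of embedded solutions, which we call admissible. Section \ref{s3} treats the associated Steklov problem. In Section \ref{s4} we prove pointwise estimates, with exponential decay along the necks. Section \ref{s5} derives compactness from the balancing identity. In Section \ref{s6} we construct the branch and prove both theorems. Two standard arguments are recorded in the appendix.

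\subsection{Notation}
We write $D$ for the open unit disk, with coordinate $w=w_1+iw_2=re^{it}$, and $D^+=\{w\in\overline D:w_2>0\}$. The words \emph{even} and \emph{odd} refer to $w\mapsto\bar w$. We fix $\alpha\in(0,1)$ and put $\rho^2=x^2+y^2$. For $a>0$ let
\[
G_a=\rho^2-f(z/a),\qquad\Omega_a=\{G_a\le0\},\qquad n=\tfrac12\nabla G_a=\Big(x,\,y,\,-\frac{f'(z/a)}{2a}\Big).
\]
The outer unit normal of $\partial\Omega_a$ is $\nu=n/|n|$, and the principal curvature along the parallels is $1/|n|$. The component $\nu_3$ is a function of $z$. It is nondecreasing by convexity, and $\nu_3(0)=0$. If $a\ge1$, then $1/(Ba)\le|n|\le 2B$ on $\partial\Omega_a$.

\section{The problem on the disk}\label{s2}

\subsection{The equation}
A \emph{solution} is a triple $(a,X,\omega)$, where $a>0$, $X=(x,y,z)\in C^{1,\alpha}(\overline D,\R^3)$ is nonconstant, $\omega\in C^\alpha(\partial D)$, the functions $x,z,\omega$ are even, $y$ is odd, and
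\begin{equation}\label{eq}
\Delta X=0\quad\text{in }D,\qquad G_a(X)=0,\quad X_r=\omega\,n(X)\quad\text{on }\partial D .
\end{equation}

\begin{lemma}\label{basic}
Every solution is smooth and weakly conformal. It maps $D$ into the interior of $\Omega_a$, and $\omega>0$.
\end{lemma}

\begin{proof}
Smoothness is part of Lemma \ref{reg}. The function
\begin{equation}\label{hopf}
4w^2X_w\cdot X_w=r^2|X_r|^2-|X_t|^2-2ir\,X_r\cdot X_t
\end{equation}
is holomorphic, real on $\partial D$ and zero at the origin. Hence it vanishes identically.

For $p\in\partial\Omega_a$ the harmonic function $h=\nu(p)\cdot(p-X)$ is nonnegative. The tangent plane at $p$ meets $\Omega_a$ in at most a segment, since one principal curvature is positive. A weakly conformal map into a line is constant, so $h\not\equiv0$, and $h>0$ in $D$. For $p=X(e^{it})$, Hopf's lemma gives $\omega(t)>0$.
\end{proof}

\subsection{Strip coordinates}
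We shall often use the conformal coordinates
\[
w=\tanh\frac{s+i\theta}2,\qquad s\in\R,\quad|\theta|\le\frac\pi2 .
\]
The set $D^+$ corresponds to $\theta>0$, and the points $w=\pm1$ to $s=\pm\infty$. On $\partial D$ we have $\cos t=\tanh s$ and $|dt|=ds/\cosh s$. In these coordinates $\nabla X\to0$ as $|s|\to\infty$. We set
\[
Z(s)=z(s,\tfrac\pi2),\qquad\hat\omega(s)=\frac{\omega}{\cosh s},\qquad q(s)=|X_s(s,\tfrac\pi2)|=\hat\omega\,|n| .
\]
Translations in $s$ are conformal automorphisms of $D$, and they map solutions to solutions.

\subsection{Admissible solutions}
Define the odd function
\[
J=(X_{w_1}\times X_{w_2})\cdot(-y,x,0)=\frac12\,\frac{\partial(z,\rho^2)}{\partial(w_1,w_2)} .
\]
A solution is \emph{admissible} if $X$ is an immersion of $\overline D$ and
\[
y>0,\qquad J>0\qquad\text{in }D^+ .
\]
In the strip, $J$ has the sign of $z_s(\rho^2)_\theta-z_\theta(\rho^2)_s$. On the line $\theta=\pi/2$ we have $(\rho^2)_\theta=2\hat\omega\rho^2$, $z_\theta=\hat\omega n_3$ and $(\rho^2)_s=-2n_3Z'$. Hence
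\begin{equation}\label{Jb}
z_s(\rho^2)_\theta-z_\theta(\rho^2)_s=2\hat\omega|n|^2Z'\qquad\text{for }\theta=\tfrac\pi2 .
\end{equation}

\begin{lemma}\label{emb}
An admissible solution satisfies $z_s>0$ in the closed strip and $z(-1)<0<z(1)$. It parametrizes an embedded free boundary minimal disk $\Sigma\subset\Omega_a$ with connected horizontal sections.
\end{lemma}

\begin{proof}
By \eqref{Jb}, $Z'>0$, so $z_s>0$ by the maximum principle. Every level set of $z$, other than the points $w=\pm1$, is therefore a graph $s=s(\theta)$ over $[-\frac\pi2,\frac\pi2]$. Since $J>0$, the function $\rho^2$ increases strictly along this graph for $\theta\ge0$. Thus $(z,\rho^2)$ is injective on the closure of $D^+$. As $y$ has the sign of $w_2$, the map $X$ is injective.

Finally, $\int_{\partial D}z_r=0$, and $z_r=\omega n_3$ with $zn_3\ge0$ and $n_3=0$ where $z=0$. If $z$ did not change sign, we would get $z_r\equiv0$, and $z$ would be constant.
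\end{proof}

For an admissible solution we denote the height and the boundary length of $\Sigma$ by
\[
\ell=z(1)-z(-1),\qquad L=2\int_\R q\,ds .
\]
Note that $|z|\le\ell\le L/2$. By \eqref{eq}, both $x$ and $y$ belong to the kernel of the quadratic form
\[
Q_\omega(v)=\int_D|\nabla v|^2-\int_{\partial D}\omega v^2\,dt,\qquad v\in H^1(D).
\]

\begin{lemma}\label{oc}
\begin{enumerate}
\item[(i)] For an admissible solution, $Q_\omega\ge0$ on odd functions, with equality only for multiples of $y$.
\item[(ii)] Every solution sufficiently close to an admissible one is admissible.
\item[(iii)] A smooth limit of admissible solutions is admissible, provided its component $z$ is not constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be an immersed solution with Gauss map $\gamma$. Rotations about the axis preserve $\Omega_a$. Hence $R=\gamma\cdot(-y,x,0)$, which is a positive multiple of $J$, lies in the kernel of the second variation
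\[
S(v)=\int_D\big(|\nabla v|^2-|\nabla\gamma|^2v^2\big)-\int_{\partial D}|X_t|\,\mathrm{II}_{\partial\Omega_a}(\gamma,\gamma)\,v^2\,dt .
\]
On odd functions, $Q_\omega$ and $S$ define eigenvalue problems in $L^2(D^+)$, with a Dirichlet condition on the diameter and a Robin condition on the arc. In each problem the first eigenvalue is simple, and its eigenfunction is the only one that does not change sign. By the strong maximum principle and Hopf's lemma, this eigenfunction has no zero in $D^+$.

For an admissible solution, $y$ and $R$ are therefore first odd eigenfunctions. This proves (i). It also shows that the second odd eigenvalues of $Q_\omega$ and $S$ are positive. Nearby solutions are close in $C^3$ by Lemma \ref{reg} and interpolation, so they are immersed and these eigenvalues stay positive. Their functions $y$ and $R$ are then again first odd eigenfunctions, which gives (ii).

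In (iii) the limit has $Z'\ge0$ and $Z'\not\equiv0$, so $z_s>0$ in the open strip. Together with Lemma \ref{basic} this shows that it is an immersion. We have $y,R\ge0$ in $D^+$, and $R\not\equiv0$ by \eqref{Jb}. Also $y\not\equiv0$, because an even map is not an immersion on the diameter. Hence $y,R>0$ in $D^+$.
\end{proof}

\section{The linear problem}\label{s3}

Let $\mu_0(\omega)\le\mu_1(\omega)\le\cdots$ be the eigenvalues of $Q_\omega$ on even functions, relative to $L^2(D)$. They depend continuously on $\omega$. The next lemma is our substitute for Sturm's theory.

\begin{lemma}\label{simple}
For an admissible solution, the even kernel of $Q_\omega$ has dimension at most one.
\end{lemma}

\begin{proof}
Otherwise it contains a function $u\not\equiv0$ with $u(1)=0$. This function is harmonic and smooth up to the boundary, and $u_r(1)=\omega u(1)=0$. By Hopf's lemma, $u$ takes both signs in every neighborhood of $w=1$.

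Let $U$ be a component of $D\cap\{u\ne0\}$. Then $u\mathbf 1_U\in H^1(D)$ and $Q_\omega(u\mathbf 1_U)=0$. The form $Q_\omega$ vanishes on the span of these functions, so there are finitely many components. Each of them meets the diameter $(-1,1)$. Indeed, if $U$ did not, the difference between $u\mathbf 1_U$ and its mirror image would be a nonzero odd function with $Q_\omega=0$. By Lemma \ref{oc}(i), $u$ would be a multiple of $y$ on $U$, and hence on $D$. This is impossible, as $u$ is even.

Consequently there are components $U_\pm$, on which $\pm u>0$, that have $1$ in their closures and contain real points $w_\pm$. Changing the sign of $u$, we may assume $w_-<w_+$. Join $w_-$ inside $U_-$ to points $p_k\to1$. Since $u$ is even, we may fold these paths into $\{w_2\ge0\}$. The $k$-th path, its mirror image and the segment $[p_k,\bar p_k]$ form a closed curve in $D$, which winds once around $w_+$ when $k$ is large. The maximum principle gives
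\[
0<u(w_+)\le\max_{[p_k,\bar p_k]}|u|\longrightarrow0 ,
\]
a contradiction.
\end{proof}

By Lemma \ref{oc}(i), the form $Q_\omega$ has index at most $N$ when $\mu_N(\omega)=0$. The inequality of Hersch, Payne and Schiffer \cite{HPS} then takes the following form. We recall its proof in the appendix.

\begin{lemma}\label{hps}
If an admissible solution has $\mu_N(\omega)=0$, then $\int_{\partial D}\omega\,dt\le2\pi N$. In particular, $L\le4\pi BN$ when $a\ge1$.
\end{lemma}

\section{Estimates along the necks}\label{s4}

In this section and in Lemma \ref{flux}, $(a,X,\omega)$ is an admissible solution with $a\ge1$, and $d$ is a number such that
\begin{equation}\label{d}
\ell\le d,\qquad|n|\ge1/d\quad\text{on }\partial\Sigma .
\end{equation}
The constants $c,C$ depend only on $B$ and $d$. When $a=1$ we may take $d=2B$.

The Dirichlet-to-Neumann map of the disk is
\[
X_r(t)=\frac1\pi\,\mathrm{p.v.}\!\int_{\partial D}\frac{X(t)-X(t')}{|e^{it}-e^{it'}|^2}\,dt' .
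\]
Taylor's formula for $G_a$ gives $|n(p)\cdot(p-p')|\le C|p-p'|^2$ for $p,p'\in\partial\Omega_a$. Taking the scalar product with $n(X(t))$ and using $|X_t|=|X_r|$, we obtain
\begin{equation}\label{quad}
|X_t(t)|\le C\int_{\partial D}\frac{|X(t)-X(t')|^2}{|e^{it}-e^{it'}|^2}\,dt' .
\end{equation}
Suppose that on the arc $|t'-t|\le\delta$ we have $|X_t|\le M$, and that $X$ oscillates there by at most $\ve$. Using $|X(t)-X(t')|\le\min\{M|t-t'|,\ve\}$ on this arc, we deduce
\begin{equation}\label{lip}
|X_t(t)|\le C(\ve M+\delta^{-1}).
\end{equation}

\begin{lemma}\label{decay}
There are $c_1,c_2>0$, depending only on $B$ and $d$, such that the set $T=\{s:q(s)\ge c_1\}$ is compact and nonempty, and
\begin{equation}\label{dec}
|X_s|=|X_\theta|\le Ce^{-\dist(s,T)/4}\quad\text{in the strip},\qquad q\ge\frac{c_1}2\quad\text{where }\dist(s,T)\le c_2 .
\end{equation}
A maximal $1$-separated subset $\{s_1,\dots,s_K\}$ of $T$ has $1\le K\le CL$ elements.
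\end{lemma}

\begin{proof}
\textbf{Step 1. A uniform bound.} Translate so that $q$ attains its maximum $M$ at $s=0$. Let $v$ be the logarithmic cutoff which equals $1$ within distance $\delta$ of $(0,\frac\pi2)$ and vanishes beyond distance $1$. Lemma \ref{oc}(i), applied to the odd extension of $v$, gives
\[
\int_{-\delta}^\delta q\,ds\le C\int_{-\delta}^\delta\hat\omega\,ds\le\frac C{|\log\delta|} .
\]
The arc $|t-\frac\pi2|\le\delta/2$ lies in $\{|s|\le\delta\}$, and $|X_t|=q\cosh s\le2M$ there. By \eqref{lip},
\[
M\le C\Big(\frac M{|\log\delta|}+\frac1\delta\Big).
\]
Fixing $\delta$ small, we get $M\le C$. The function $|X_s|=|X_\theta|$ is subharmonic, so it obeys the same bound in the whole strip. Lemma \ref{reg} then gives $|q'|\le C$.

\medskip\noindent
\textbf{Step 2. A quadratic inequality.} Let
\[
m(s)=\max_{s'}\,q(s')e^{-|s-s'|/4} .
\]
We claim that
\begin{equation}\label{m}
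|X_s(s,\theta)|\le3m(s),\qquad q(s)\le C_0\,m(s)^2 .
\end{equation}
It suffices to take $s=0$. On the boundary of the strip, $|X_s|$ is bounded by the harmonic function $3m(0)\cosh(s/4)\cos(\theta/4)$. The first inequality follows from the maximum principle. It implies $|X(0,\frac\pi2)-X(0,-\frac\pi2)|\le3\pi m(0)$. Moreover,
\[
|X(s',\pm\tfrac\pi2)-X(0,\pm\tfrac\pi2)|\le m(0)\,|s'|e^{|s'|/4} .
\]
On the lines $\theta=\pm\frac\pi2$ the measure $|i-e^{it'}|^{-2}dt'$ equals $\frac12(\cosh s'\mp1)^{-1}ds'$. Hence \eqref{quad} at $t=\frac\pi2$ yields
\[
q(0)\le Cm(0)^2\int_\R\left(\frac{s^2e^{|s|/2}}{\cosh s-1}+\frac{1+s^2e^{|s|/2}}{\cosh s+1}\right)ds\le C_0\,m(0)^2 .
\]

\medskip\noindent
\textbf{Step 3. Conclusion.} Put $c_1=1/C_0$. Given $s$, let $s'$ realize the maximum that defines $m(s)$. Then
\[
q(s')e^{-|s-s'|/4}=m(s)\ge m(s')e^{-|s-s'|/4},
\]
so $m(s')=q(s')>0$. By \eqref{m}, $q(s')\ge c_1$. Thus $s'\in T$ and $m(s)\le Me^{-\dist(s,T)/4}$, which proves the first part of \eqref{dec}. The second part follows from $|q'|\le C$. It shows that each $s_j$ contributes a definite amount to $\int q=L/2$, so $K\le CL$.
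\end{proof}

The decay estimate gives a converse to Lemma \ref{hps}.

\begin{lemma}\label{count}
If $\mu_N(\omega)\le0$, then $N\le CL$.
\end{lemma}

\begin{proof}
Let $E$ be the union of the intervals $[s_j-R_0,s_j+R_0]$, where $R_0\ge1$, and let $\sigma(s)=\dist(s,E)$. By \eqref{dec}, $\hat\omega\le C$ everywhere and $\hat\omega\le Ce^{-(R_0+\sigma)/4}$ outside $E$.

Divide the part of the boundary over $E$ into intervals with lengths in $[\delta,2\delta]$. On each of them erect a square inside the strip. If $v$ has mean zero on one of these intervals, the trace and Poincar\'e inequalities bound $\int\hat\omega v^2$ over the interval by $C\delta\int|\nabla v|^2$ over its square.

Next let $\bar v(s)$ be the mean of $v(s,\cdot)$, and require that $\bar v=0$ on $\partial E$. For $s$ in a component $E'$ of $\R\setminus E$,
\[
v(s,\pm\tfrac\pi2)^2\le2\pi\int v_\theta(s,\theta)^2\,d\theta+\frac2\pi\,\sigma(s)\int_{E'}\!\int v_s^2\,d\theta\,ds' .
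\]
Hence $\int\hat\omega v^2$ over $E'$ is at most $Ce^{-R_0/4}\int|\nabla v|^2$ over the part of the strip above $E'$.

Fix $\delta$ small and $R_0$ large. We have imposed at most $CK$ linear conditions. Under these conditions $Q_\omega(v)\ge\frac12\int|\nabla v|^2>0$, unless $v=0$. Therefore $N+1\le CK\le CL$.
\end{proof}

\section{The balancing identity and compactness}\label{s5}

\subsection{The vertical flux}
The vertical force transmitted across the curve $\{s=\mathrm{const}\}$ is
\[
\Phi(s)=\int_{-\pi/2}^{\pi/2}z_s(s,\theta)\,d\theta>0 .
\]
Since $z$ is harmonic, $\Phi'=-2q\,\nu_3(Z)$. As $\Phi(\pm\infty)=0$, this force balances the one exerted by the wall on either side:
\begin{equation}\label{bal}
\Phi(s)=2\int_s^\infty q\,\nu_3(Z)\,ds'=-2\int_{-\infty}^sq\,\nu_3(Z)\,ds',\qquad\int_\R\Phi\,ds=\pi\ell .
\end{equation}
The function $\nu_3(Z)$ is nondecreasing in $s$. Hence
\begin{equation}\label{P}
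P:=\max\Phi=2\int_\R q\,\nu_3(Z)^+\,ds=\frac12\int_{\partial\Sigma}|\nu_3| .
\end{equation}

\begin{lemma}\label{flux}
Under \eqref{d} we have $P\le C$ and
\begin{align}
\ell&\le CLP\log(2+1/P),\label{f1}\\
P&\le Ca^{-2}L\,\ell\,(\kappa+\ell),\label{f2}\\
\diam T&\le CL\,\ell/P.\label{f3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{dec}, $\Phi(s)\le C\max_je^{-|s-s_j|/4}$. Thus $P\le C$, and \eqref{f1} follows from
\[
\pi\ell\le\sum_{j=1}^K\int_\R\min\{P,\,Ce^{-|s-s_j|/4}\}\,ds\le CKP\log(2+1/P).
\]
On $\partial\Sigma$ we have $|z|\le\ell$, and therefore
\[
|\nu_3|\le\frac d{2a}\,|f'(z/a)|\le Ca^{-2}\ell(\kappa+\ell).
\]
Together with \eqref{P}, this gives \eqref{f2}.

Let $\min T\le s\le\max T$, and suppose first that $Z(s)\ge0$. By \eqref{dec}, $\int_s^\infty q\ge c$. Monotonicity and \eqref{bal} give $\Phi(s)\ge c\,\nu_3(Z(s))$. Consequently
\[
P=\Phi(s)+2\int_{-\infty}^sq\,\nu_3(Z)^+\,ds'\le\Phi(s)+L\,\nu_3(Z(s))\le CL\,\Phi(s).
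\]
The case $Z(s)\le0$ is symmetric. Integrating in $s$ gives \eqref{f3}.
\end{proof}

\subsection{A forbidden height}
This is the only place where the smallness of $\kappa$ is used.

\begin{proposition}\label{gap}
If \eqref{range} holds, with suitable constants depending only on $B$, then no admissible solution satisfies
\[
a\ge1,\qquad\mu_N(\omega)=0,\qquad\ell=N^{-3}.
\]
\end{proposition}

\begin{proof}
For large $N$, such a solution has $|n|\ge\rho\ge\frac12$ on $\partial\Sigma$, so we may take $d=2$. By Lemma \ref{hps}, $L\le CN$. Hence \eqref{f2} gives
\[
P\le\bar P:=CN^{-2}(\kappa+N^{-3}),
\]
where we may assume $\bar P\ge N^{-5}$. The function $P\log(2+1/P)$ is increasing. So \eqref{f1} gives $N^{-3}\le CN\bar P\log N$, that is,
\[
1\le C\big(\kappa N^2+N^{-1}\big)\log N .
\]
This contradicts \eqref{range}.
\end{proof}

\subsection{Compactness above that height}
Let $\mathcal K_N$ be the set of admissible solutions with
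\[
a\ge1,\qquad\mu_N(\omega)=0,\qquad\ell\ge N^{-3},\qquad z(0)=0 .
\]

\begin{proposition}\label{cpt}
The set $\mathcal K_N$ is compact in the smooth topology.
\end{proposition}

\begin{proof}
Consider a sequence $(a_k,X_k,\omega_k)$ in $\mathcal K_N$. In this proof the constants may depend on $N$. By Lemma \ref{hps}, $L_k$ and $\ell_k$ are bounded.

Suppose that $a_k\to\infty$ along a subsequence. Then $\rho^2=f(z/a_k)\to1$ uniformly on $\partial\Sigma_k$, so \eqref{d} holds with a fixed $d$. By \eqref{f2}, $P_k\to0$, and by \eqref{f1}, $\ell_k\to0$. This is a contradiction. We may thus assume that $a_k$ converges, and \eqref{d} again holds with a fixed $d$.

By \eqref{f1}, $P_k$ is bounded away from zero. By \eqref{f3}, $\diam T_k$ is bounded. Let $\tilde X_k$ be a translate of $X_k$ whose set $T$ contains $0$. Then \eqref{dec} gives $\tilde q_k\le Ce^{-|s|/4}$, that is,
\[
|\partial_t\tilde X_k|\le C|\sin t|^{-3/4}\qquad\text{on }\partial D .
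\]
So the maps $\tilde X_k$ are equicontinuous on $\partial D$. Applying \eqref{lip} at a maximum point of $|\partial_t\tilde X_k|$, with a small fixed $\delta$, we bound $|\nabla\tilde X_k|$ on $\partial D$, and hence on $\overline D$. By Lemma \ref{reg}, a subsequence converges smoothly on $\overline D$. The limit has height at least $N^{-3}$, so it is admissible by Lemma \ref{oc}(iii).

By Lemma \ref{emb}, the third component of the limit does not vanish at $w=\pm1$. Hence the unique zero of $\tilde z_k$ on the diameter stays away from $\pm1$. Since $z_k(0)=0$, the translations are bounded. A subsequence of $X_k$ therefore converges smoothly, and its limit belongs to $\mathcal K_N$.
\end{proof}

\section{The branch of minimal disks}\label{s6}

We use the following form of the theorems of Crandall and Rabinowitz \cite{CR,Rab}. It is \cite[Theorem 4.3]{SW}, and it rests on the degree theory of \cite{PR}.

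\begin{proposition}\label{global}
Let $\mathcal X,\mathcal Y$ be Banach spaces, let $\mathcal O\subset\R\times\mathcal X$ be open and connected, and let $F:\mathcal O\to\mathcal Y$ be a smooth map with $F(a,0)=0$ for $(a,0)\in\mathcal O$. Assume that $D_UF(a,U)$ is Fredholm of index zero throughout $\mathcal O$. Let $(a_*,0)\in\mathcal O$, and assume that the kernel of $D_UF(a_*,0)$ is spanned by a vector $U_*$ such that $\partial_aD_UF(a_*,0)U_*$ is not in the range of $D_UF(a_*,0)$.

Then $(a_*,0)$ belongs to the closure in $\mathcal O$ of $\{F=0,\ U\ne0\}$. Its connected component in this closure either is not compact, or contains a point $(a,0)$ with $a\ne a_*$.
\end{proposition}

\subsection{The functional setting}
We identify maps on $\partial D$ with their harmonic extensions and write $\Lambda X=X_r$. To remove the invariance under translations we add one equation and one unknown $\lambda\in\R$. Define
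\[
F(a,X,\omega,\lambda)=\big(\Lambda X-\omega\,n(X)-\lambda e_3,\ \ G_a(X),\ \ z(0)\big).
\]
This is a smooth map from $(0,\infty)\times C^{1,\alpha}\times C^\alpha\times\R$ to $C^\alpha\times C^{1,\alpha}\times\R$. All function spaces carry the parities of Section \ref{s2}. If $F_1,F_2$ are the first two entries of $F$, then
\begin{equation}\label{noether}
X_r\cdot X_t=F_1\cdot X_t+\tfrac12\omega\,\partial_tF_2+\lambda z_t\qquad\text{on }\partial D .
\end{equation}
For every harmonic $X$ the function \eqref{hopf} vanishes to second order at the origin. So the left side of \eqref{noether} is orthogonal to $\sin t$, whereas $\int z_t\sin t\,dt=-\pi z_{w_1}(0)$. It follows that the zeros of $F$ with $z_{w_1}(0)>0$ have $\lambda=0$. They are solutions in the sense of Section \ref{s2}.

\begin{lemma}\label{fred}
At a solution, the derivative of $F$ in $(X,\omega,\lambda)$ is Fredholm of index zero.
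\end{lemma}

\begin{proof}
Discarding the unknown $\lambda$ together with the last equation does not change the index. Up to a compact operator, what remains is
\[
(V,\eta)\longmapsto\big((\Lambda+1)V-\eta n,\ 2n\cdot V\big),
\]
where $n=n(X)$ is smooth and nowhere zero. Since $\Lambda+1:C^{1,\alpha}\to C^\alpha$ is invertible, we can eliminate $V$. We are left with
\[
\eta\longmapsto n\cdot(\Lambda+1)^{-1}(\eta n)=|n|^2(\Lambda+1)^{-1}\eta+n\cdot\big[(\Lambda+1)^{-1},n\big]\eta,
\]
acting from even $C^\alpha$ functions to even $C^{1,\alpha}$ functions. The first term is invertible. The commutator is a pseudodifferential operator of order $-2$, so the second term is compact.
\end{proof}

\subsection{The meridian disks}
Let $\Psi_a$ be the conformal map of $D$ onto the smooth convex domain
\[
M_a=\{z+iy:\ y^2<f(z/a)\},
\]
with $\Psi_a(0)=0$ and $\Psi_a'(0)>0$. Then
\[
X^a=(0,\operatorname{Im}\Psi_a,\operatorname{Re}\Psi_a),\qquad\omega^a=|\Psi_a'|/|n|
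\]
is a solution. It is admissible, since $J=y|\Psi_a'|^2$. Conversely, consider an admissible solution with $x\equiv0$ and $z(0)=0$. By Lemma \ref{emb}, $z+iy$ is a conformal diffeomorphism onto $M_a$, with positive Jacobian and positive derivative at $0$. So $X=X^a$.

At $X^a$ the derivative of $F$ splits into two blocks. The first acts on the variation of $x$ and equals $\Lambda-\omega^a$ on even functions. The second is the derivative of the problem restricted to $x=0$.

\begin{lemma}\label{block}
The second block is invertible, and $(X^a,\omega^a)$ depends smoothly on $a$.
\end{lemma}

\begin{proof}
The first block has index zero, so by Lemma \ref{fred} the second one does too. Let $(V,\eta,\dot\lambda)$ be in its kernel, with $V=(0,V_2,V_3)$. Linearizing \eqref{noether}, we get
\[
X^a_r\cdot V_t+V_r\cdot X^a_t=\dot\lambda z_t .
\]
As before, the left side is orthogonal to $\sin t$, so $\dot\lambda=0$. Then $w^2X^a_w\cdot V_w$ is real on $\partial D$, and it vanishes identically. For $W=V_3+iV_2$ we have $2X^a_w\cdot V_w=\Psi_a'\,\overline{W_{\bar w}}$. Hence $W$ is holomorphic, and $W(0)=0$.

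The condition $n\cdot V=0$ says that the holomorphic function $W/(w\Psi_a')$ is imaginary on $\partial D$, so it is an imaginary constant. It is also real on the diameter. Thus $V=0$, and then $\eta=0$.

The implicit function theorem now gives a smooth curve of solutions with $x\equiv0$ through $X^a$. They are admissible by Lemma \ref{oc}(ii), so they are the meridian disks.
\end{proof}

\begin{lemma}\label{cross}
For $N\ge C(B)$ there is exactly one $a_N>0$ with $\mu_N(\omega^{a_N})=0$, and $a_N>1$. If $u$ spans the even kernel of $Q_{\omega^{a_N}}$, then
\[
\int_{\partial D}\partial_a\omega^a\big|_{a=a_N}\,u^2\,dt>0 .
\]
\end{lemma}

\begin{proof}
For a function $v(y,z)$ on $M_1$, even in $y$, put $v^a=v(\operatorname{Im}\Psi_a,a^{-1}\operatorname{Re}\Psi_a)$. Along $\partial M_a$ we have $\omega^a\,dt=|dz|/|y|$. A change of variables gives
\begin{equation}\label{scale}
\frac1a\,Q_{\omega^a}(v^a)=\int_{M_1}\big(v_y^2+a^{-2}v_z^2\big)-\int_{\partial M_1}v^2\,\frac{|dz|}{|y|} .
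\end{equation}
For large $a$ this form is negative definite on polynomials in $z$ of degree at most $N$, so $\mu_N(\omega^a)<0$. On the other hand, $|\partial M_1|\le4B+4$, so Lemma \ref{count} gives $\mu_N(\omega^1)>0$ for $N\ge C(B)$. Hence there is a zero $a_N>1$.

At any value of $a$, a nonzero even element $v$ of the kernel of \eqref{scale} has $v_z\not\equiv0$. Otherwise $v_{yy}=0$ and $v$ is constant, whereas the form is negative on nonzero constants. Now suppose that $\mu_N(\omega^a)=0$. Then \eqref{scale} is nonpositive on the span of the first $N+1$ even eigenfunctions, and it becomes negative definite on this fixed space when $a$ is increased. So the zero is unique.

Finally, write $u=v^{a_N}$ and differentiate \eqref{scale} at $a_N$. The term containing $\partial_av^a$ drops out because $u$ is in the kernel. We obtain
\[
\int_{\partial D}\partial_a\omega^a\,u^2\,dt=2a_N^{-2}\int_{M_1}v_z^2>0 .\qedhere
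\]
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N$ satisfy \eqref{range}. We claim that $\mathcal K_N$ contains a solution with $a=1$. Suppose that it does not.

Consider the open set on which $a>0$, $z_{w_1}(0)>0$ and the derivative of $F$ in $(X,\omega,\lambda)$ is Fredholm of index zero. It contains $\mathcal K_N$ and all the meridian disks. Let $\mathcal O$ be its component containing the latter. We apply Proposition \ref{global} in the variable $U=(X-X^a,\omega-\omega^a,\lambda)$, with $a_*=a_N$. By Lemmas \ref{simple} and \ref{block}, the kernel is spanned by the variation $u$ of $x$. The range consists of the data whose $x$-component is orthogonal to $u$. The transversality condition is therefore Lemma \ref{cross}. Let $\mathcal C$ be the resulting component.

The set $\mathcal C\cap\mathcal K_N$ contains the meridian disk at $a_N$, whose height is at least $|I|\ge c>N^{-3}$. It is compact by Proposition \ref{cpt}. We show that it is also open in $\mathcal C$.

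At one of its points we have $a>1$ by assumption, and $\ell>N^{-3}$ by Proposition \ref{gap}. By Lemma \ref{simple} we also have
\[
\mu_{N-1}(\omega)<0<\mu_{N+1}(\omega).
\]
These strict inequalities persist for nearby zeros of $F$, and so does admissibility, by Lemma \ref{oc}(ii). If such a zero is not a meridian disk, then $x\not\equiv0$ lies in the even kernel of $Q_\omega$, which forces $\mu_N(\omega)=0$. Every point of $\mathcal C$ is a limit of zeros that are not meridian disks. Hence all nearby points of $\mathcal C$ belong to $\mathcal K_N$.

It follows that $\mathcal C\subset\mathcal K_N$ and that $\mathcal C$ is compact. By the uniqueness in Lemma \ref{cross}, it contains no second meridian disk. This contradicts Proposition \ref{global}, and the claim is proved.

Let $\Sigma_N\subset\Omega$ be the disk given by the claim. It is embedded and has connected horizontal sections by Lemma \ref{emb}. Since $a=1$, we may take $d=2B$. By \eqref{P} and Lemma \ref{flux},
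\begin{equation}\label{final}
\int_{\partial\Sigma_N}|\nu_3|\le C,\qquad\int_{\Sigma_N}|\nabla z|^2=\int_{\partial\Sigma_N}z\,\nu_3\le C .
\end{equation}
This gives (2). By conformality and Lemma \ref{hps},
\[
2|\Sigma_N|=\int_D|\nabla X|^2=\int_{\partial D}\omega\rho^2\,dt+\int_D|\nabla z|^2\le2\pi N+C .
\]
Since $\Omega$ contains a ball of radius $c(B)$ about the origin, $X\cdot\nu\ge c$ on $\partial\Omega$. Lemma \ref{count} then gives
\[
2|\Sigma_N|=\int_{\partial\Sigma_N}X\cdot\nu\ge cL\ge cN .
\]
This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\kappa=0$, so Theorem \ref{thm2} applies to all $N\ge C$ and gives (1) and (2).

For (3), fix $\eta>0$. Let $0\le\psi(z)\le1$ be a cutoff that equals $1$ where $f\le1-\eta$ and vanishes where $f\ge1-\eta/2$. By convexity, $|\nu_3|\ge c_\eta>0$ on its support. We apply the first variation formula to the field $\psi^2\,(x,y,0)$. The divergence of $(x,y,0)$ along $\Sigma_N$ is $2-|\nabla z|^2\ge1$, so
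\[
\int_{\Sigma_N}\psi^2\le\int_{\partial\Sigma_N}\psi^2+2\int_{\Sigma_N}\psi|\psi'||\nabla z| .
\]
By \eqref{final} and the Cauchy--Schwarz inequality, $\int_{\Sigma_N}\psi^2\le C_\eta$.

For (4) we use \cite[Theorem 1.4]{CF}. It states that, in a compact three-manifold with nonnegative scalar curvature and strictly mean convex boundary, the area of a compact, connected, embedded free boundary minimal surface with nonempty boundary is bounded in terms of its Morse index. Since $|\Sigma_N|\to\infty$, the index tends to infinity.
\end{proof}

\section{Appendix: Regularity and the length bound}

\subsection{Boundary regularity}

\begin{lemma}\label{reg}
Every solution is smooth on $\overline D$. In the disk or in the strip, a bound on $|\nabla X|$ implies bounds on all derivatives of $X$, locally uniformly in $a$. If $a\ge1$ and $|n|\ge1/d$ on $X(\partial D)$, the bound on $|\nabla^2X|$ depends only on $B$, $d$ and the bound on $|\nabla X|$.
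\end{lemma}

\begin{proof}
Interior estimates follow from harmonicity. Near a boundary point, let $Y=(Y_1,Y_2,Y_3)$ be the expression of $X$ in Fermi coordinates of $\partial\Omega_a$, with $Y_3$ the distance to $\partial\Omega_a$. The gradient bound ensures that a half-disk of definite size is mapped into one chart. If $\Gamma$ denotes the Christoffel symbols of the chart, \eqref{eq} becomes
\[
\Delta Y=-\Gamma(Y)(\nabla Y,\nabla Y),
\]
with zero Dirichlet data for $Y_3$ and zero Neumann data for $Y_1$ and $Y_2$. The right side is bounded. The scalar $W^{2,p}$ estimates give a $C^{1,\alpha}$ bound, and Schauder estimates then control all higher derivatives. Under the last hypothesis, \eqref{B} controls the size of the charts and the $C^1$ norm of $\Gamma$ in terms of $B$ and $d$.
\end{proof}

\subsection{Proof of Lemma \ref{hps}}
We follow \cite{HPS}. The form $Q_\omega$ is nonnegative on a subspace $H\subset H^1(D)$ of codimension $N$. Put $\bar\omega=\frac1{2\pi}\int_{\partial D}\omega\,dt$, and parametrize $\partial D$ by $\tau\in[0,2\pi]$, with $d\tau=\omega\,dt/\bar\omega$.

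Consider the holomorphic functions $u+iv$ for which $u|_{\partial D}$ is a trigonometric polynomial of degree at most $N$ in $\tau$. They form a real vector space of dimension $2N+2$. Hence there is a nonzero one with $u,v\in H$. It is not constant, because $Q_\omega(1)<0$. With norms taken in $L^2(d\tau)$,
\[
\bar\omega\max\{\|u\|^2,\|v\|^2\}\le\int_D|\nabla u|^2=\int_D|\nabla v|^2=-\int_{\partial D}v\,u_\tau\,d\tau\le N\|u\|\,\|v\| .
\]
Thus $\bar\omega\le N$. The bound on $L=\int_{\partial D}\omega|n|\,dt$ follows from $|n|\le2B$. \qed

\end{document}
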